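\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\e}{\varepsilon}

\title{Representation growth of expanders and sofic dimension}
\author{Claude}
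\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wigderson asked how many irreducible representations of dimension at most $N$ a finite group can have if it has $r$ generators with a fixed spectral gap. We show that the growth is factorial, rather than exponential. The number is at most $C^N(N!)^{r-1}$, and for every $\eta>0$ there are expander families for which it is at least $(N!)^{r-1-\eta}$. We also obtain a group with property $(\tau)$ whose subgroup growth is factorial along a sequence of indices.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how many low-dimensional representations an expander group can have. The answer lies on the scale $N\log N$ at which sofic dimension counts permutation models, and the examples come from a count of that kind.

For $r\geq2$ and $\e>0$, consider the finite groups which have a generating set of at most $r$ elements with Kazhdan constant at least $\e$. Let $R_{r,\e}(N)$ be the largest number of inequivalent irreducible complex representations of dimension at most $N$ that such a group can have. Wigderson's question, which is implicit in \cite{MW} and recorded in \cite{Pis}, asks for the growth of $R_{r,\e}(N)$.

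\begin{theorem}\label{th1}
For all $r\geq 2$ and $\e>0$ there is a $C$ such that $R_{r,\e}(N)\leq C^N(N!)^{r-1}$ for all $N$. The exponent is optimal, in the sense that
\[
\lim_{\e\to0}\,\liminf_{N\to\infty}\frac{\log R_{r,\e}(N)}{N\log N}=r-1.
\]
\end{theorem}

Thus $\log R_{r,\e}(N)$ has order $N\log N$ for every sufficiently small $\e$, already for two generators. The lower bound comes from direct powers of the alternating groups $\Alt(n)$.

\begin{theorem}\label{th2}
For all $r\geq2$ and $\eta>0$ there is an $\e>0$ with the following property. For every large $n$ there is an $M\geq (n!)^{r-1-\eta}$ such that $\Alt(n)^M$ has a generating set of at most $r$ elements with Kazhdan constant at least $\e$.
\end{theorem}

\begin{remark}
If $n\geq5$ and $\Alt(n)^M$ is generated by $r$ elements, then $M\leq(n!)^{r-1}$, because the coordinates give generating tuples which are inequivalent under automorphisms. So Theorem \ref{th2} says that nearly the largest power which can be generated at all can be generated as an expander.
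\end{remark}

As an application we construct a finitely generated group with property $(\tau)$ which has at least $(n!)^{1/2}$ subgroups of index $n$ for infinitely many $n$ (Corollary \ref{C-tau}).

We turn to the history of the problem and to the sources of the proof.

A packing argument in the unitary group, due to Wassermann \cite{Was} and to de la Harpe, Robertson and Valette \cite{HRV}, gives $R_{r,\e}(N)\leq \exp(CN^2)$. Meshulam and Wigderson \cite{MW} reduced the bound to $\exp(CN)$ for monomial groups. They also showed that an exponential bound for a group $H$ is what allows a bounded number of $H$-orbits to expand the additive group of $\F_p[H]$, for $p$ prime to $|H|$. The resulting semidirect products have exponentially many representations, and it was natural to ask whether the exponential bound holds for all finite groups. Pisier \cite{Pis} proved that $\exp(CN^2)$ is the correct order in a relaxed problem, where a gap is required only in the tensor products of pairs of the representations being counted. His result leaves the original problem open, and we know of no later improvement of either bound for it. Theorem \ref{th1} shows that neither $N$ nor $N^2$ is the right exponent.

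Sofic dimension was introduced for equivalence relations by Dykema, Kerr and Pichot \cite{DKP}. It is the logarithm of the number of permutation models on $n$ points, normalized by $n\log n$. Two of their ideas guide our construction. The first is that on this scale one may pass to a well separated family of models at arbitrarily small cost. The second is that the count is additive under free products, since one factor may be conjugated by a nearly arbitrary permutation. We take a copy of $\Alt(n)$, conjugate it by every member of a large family of models at once, and consider the group generated in the product. The number $r-1$ is the sofic dimension of the free group of rank $r$, less one for relabelling.

Separation of the models concerns pairs of coordinates, whereas expansion concerns all tensor products. The new point is that one can pass from the first to the second if the models are separated by a \emph{linear} code. Short words in the two copies of $\Alt(n)$ then compute enough linear functions of the model, and a spectral gap for elementary matrices extends this to all functions of the model (Proposition \ref{P-main}).

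Several ingredients are borrowed. We use Kassabov's theorem that the alternating groups are expanders \cite{Kas}, and his idea of treating many commuting subgroups at once as $\EL_3$ of a product ring \cite{Kas,Kas2}. Lemma \ref{L-EL} is an instance of the angle criterion of \cite{DJ,EJ}. Good codes serve as expanding sets of abelian groups as in \cite{ALW,MW}. Computing with commutators is familiar from \cite{Bar}, and the placement of generators in Lemma \ref{L-two} follows \cite{NN}. The upper bound in Theorem \ref{th1} depends on the classification of finite simple groups, while Theorem \ref{th2} does not.

\section{Definition of $\rho(r,\e)$, Kazhdan constants, and controlled sets}\label{S-def}

Representations are unitary and finite-dimensional. Given a vector $\xi$ in a representation of a finite group $G$ and a subset $T\subseteq G$, put
\[
|T|_\xi=\max_{t\in T}\|t\xi-\xi\|.
\]
The \emph{Kazhdan constant} $\kappa(G,S)$ is the infimum of $|S|_\xi$ over the unit vectors $\xi$ in representations with no nonzero invariant vector. If $|S|\leq r$, the spectral gap of the normalized Laplacian of the Cayley graph lies between $\kappa(G,S)^2/2r$ and $\kappa(G,S)^2/2$. For fixed $r$, bounding one of these quantities below is therefore the same as bounding the other.

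\begin{definition}
We set
\[
\rho(r,\e)=\limsup_{N\to\infty}\frac{\log R_{r,\e}(N)}{N\log N},
\]
and we write $\underline\rho(r,\e)$ for the corresponding lower limit.
\end{definition}

\begin{definition}
Let $S,T\subseteq G$. We say that $S$ \emph{controls} $T$ with constant $C$ if $|T|_\xi\leq C|S|_\xi$ for every vector $\xi$ in every representation of $G$.
\end{definition}

Control is transitive, with the constants multiplying, and it is preserved by homomorphisms. A set $S$ controls, with constant $C$, the words of length at most $C$ in $S\cup S^{-1}$.

\begin{lemma}\label{L-control}
Let $T$ be a subset of a finite group $H$.
\begin{enumerate}
\item If $\kappa(H,T)\geq\kappa>0$, then $T$ controls $H$ with constant $2/\kappa$.
\item If $T$ controls $H$ with constant $C$, then $T$ generates $H$ and $\kappa(H,T)\geq1/C$.
\item Let $h$ be a random element of $T$. If $\E\|h\xi-\xi\|^2\geq c\|\xi\|^2$ for every vector in every nontrivial irreducible representation, then $\kappa(H,T)\geq\sqrt c$.
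\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi'$ be the component of $\xi$ orthogonal to the invariant vectors. Averaging over $H$ gives $\|\xi'\|\leq|H|_\xi\leq2\|\xi'\|$. This proves (1) and the inequality in (2). To see that $T$ generates, apply the hypothesis of (2) to the indicator of the trivial coset in $\ell^2(H/\langle T\rangle)$. For (3), both sides of the assumed inequality are additive over a decomposition into irreducible representations.
\end{proof}

We use Kassabov's theorem in the following form.

\begin{theorem}[\cite{Kas}]\label{T-Kas}
There are $r_0$ and $\kappa_0>0$ such that for every $n\geq5$ the group $\Alt(n)$ has a generating set of at most $r_0$ elements with Kazhdan constant at least $\kappa_0$.
\end{theorem}

\section{Preliminary technical lemmas}

The first lemma collects elementary factorizations.

\begin{lemma}\label{L-factor}
Let $n\geq5$. Every $g\in\Alt(n)$ is a product of at most four commutators $[t,t']$ with $t^3=t'^3=1$. For every $L\geq1$, it is also a product of at most $8\lceil n/L\rceil$ permutations, each of which consists of at most $L$ disjoint $3$-cycles.
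\end{lemma}

\begin{proof}
Write $g=i_1i_2$ with $i_1^2=i_2^2=1$. If $i_1$ and $i_2$ are odd, choose a transposition $\tau_j$ from the cycle decomposition of $i_j$, and write $g=(i_1\tau_1)(\tau_1\tau_2)(\tau_2i_2)$. A $3$-cycle is a product of two double transpositions, so in all cases $g$ is a product of at most four even involutions.

An even involution is a product of disjoint double transpositions, and a double transposition is a commutator of two $3$-cycles on the same four points. This proves the first assertion. Since $[t,t']$ is the product of $t$ and a conjugate of $t^{-1}$, it follows that $g$ is a product of eight permutations whose cubes are trivial. Splitting each of them gives the second assertion.
\end{proof}

Write $\F$ for the field with five elements. For a ring $A$, let $e_{ij}(a)$ denote the elementary $3\times3$ matrices and $\EL_3(A)$ the group they generate.

\begin{lemma}\label{L-EL}
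Let $A$ be a finite commutative unital $\F$-algebra, and let $U\subseteq A$ be a subspace which contains $1$ and generates $A$. Put $X_1=e_{12}(U)$, $X_2=e_{23}(U)$ and $X_3=e_{31}(U)$. Then
\[
\kappa(\EL_3(A),X_1\cup X_2\cup X_3)\geq 1/4.
\]
\end{lemma}

\begin{proof}
The relations $[e_{ij}(a),e_{jk}(b)]=e_{ik}(ab)$ show that the $X_i$ generate $\EL_3(A)$. In any representation of $X_i$, let $P_i$ be the projection onto the invariant vectors and put $Q_i=1-P_i$.

Fix $i\neq j$ and a nontrivial irreducible representation of $H=\langle X_i,X_j\rangle$. We claim that $\|P_iP_j\|\leq 5^{-1/2}$. In dimension one, $P_iP_j=0$. In general the commutators are central in $H$, so they act as scalars. For $x\in X_i$ and $y\in X_j$ we have
\[
P_iyP_i=P_ixyx^{-1}P_i=[x,y]P_iyP_i.
\]
Hence $P_iyP_i=0$ unless the image of $y$ commutes with that of $X_i$. In dimension greater than one these $y$ form a proper subgroup of $X_j$, which has index at least $5$. Averaging over $y$ gives $\|P_iP_jP_i\|\leq1/5$, as claimed.

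Put $c=5^{-1/2}$. Since $\|P_i+P_j\|\leq1+\|P_iP_j\|$, in any representation of $H$ the operator $Q_i+Q_j$ has no spectrum in $(0,1-c)$. That is,
\[
(Q_i+Q_j)^2\geq(1-c)(Q_i+Q_j).
\]
Now take a nontrivial irreducible representation of $\EL_3(A)$, and let $Q=Q_1+Q_2+Q_3$. Summing over the three pairs gives $Q^2+Q\geq2(1-c)Q$. As $Q$ is positive and has trivial kernel, $Q\geq1-2c>1/10$.

Choose $i$ uniformly and then $h$ uniformly in $X_i$. Then $\E\|h\xi-\xi\|^2=\frac23\langle Q\xi,\xi\rangle\geq\|\xi\|^2/15$, and Lemma \ref{L-control}(3) applies.
\end{proof}

The next lemma is needed only to obtain the exact exponent $r-1$.

\begin{lemma}\label{L-two}
For every $\eta>0$ there is a $C$ such that for all large $n$ there are $a,b\in\Alt(n)$ with the following properties: $b^3=1$, $b$ moves at most $\eta n$ points, and $\{a,b\}$ controls $\Alt(n)$ with constant $C$.
\end{lemma}

\begin{proof}
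In this proof ``bounded'' means bounded in terms of $\eta$. Let $k=8r_0$, and fix an odd integer $q$ larger than $2^{k+2}$ and $2k/\eta$. For large $n$ there is an $a\in\Alt(n)$ all of whose cycles have length $q$ or $q+2$. Let $Y$ contain one point of each cycle, and put $E=Y\cup aY$. Then $n/(q+2)\leq|Y|\leq n/q$.

By Theorem \ref{T-Kas} and Lemmas \ref{L-control} and \ref{L-factor}, there are $t_1,\dots,t_k\in\Alt(E)$ with $t_i^3=1$ whose commutators control $\Alt(E)$ with an absolute constant. The sets $a^sE$, for even $s$ with $|s|\leq2^k$, are pairwise disjoint. Define
\[
b=\prod_{i=1}^k a^{2^i}t_ia^{-2^i},\qquad b_i=a^{-2^i}ba^{2^i}.
\]
Then $b^3=1$, and $b$ moves at most $2k|Y|\leq\eta n$ points.

The permutation $b_i$ acts as $t_i$ on $E$, and it is supported on the sets $a^{2^l-2^i}E$ with $1\leq l\leq k$. For $i\neq j$, the equation $2^l-2^i=2^{l'}-2^j$ forces $l=i$ and $l'=j$. The supports of $b_i$ and $b_j$ therefore meet only in $E$, and $[b_i,b_j]=[t_i,t_j]$. It follows that $\{a,b\}$ controls $\Alt(E_s)$ with a bounded constant, where $E_s=a^sE$ and $0\leq s\leq q+1$.

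The sets $E_s$ cover all $n$ points, and $|E_s\cap E_{s-1}|\geq|Y|$. Let $T$ be a set of at most $|Y|$ points. For $s=q+1,q,\dots,1$ in turn, use an element of $\Alt(E_s)$ to move the part of the current image of $T$ which lies in $E_s$ into $E_s\cap E_{s-1}$. This carries $T$ into $E_0$. Hence every even permutation which moves at most $|Y|$ points is a word of bounded length in the groups $\Alt(E_s)$. By Lemma \ref{L-factor}, so is every element of $\Alt(n)$.
\end{proof}

\section{Permutation models and linear codes}

In this section $V$ is a set of $n$ points and $K=\Alt(V)$. For a nonempty family $\cW\subseteq K^\ell$ of tuples $w=(w_1,\dots,w_\ell)$, we regard $K^\cW$ as the group of functions from $\cW$ to $K$. It contains the subgroup $\Delta\cong K$ of constant functions and the tautological elements $x_1,\dots,x_\ell$, given by $x_i(w)=w_i$. Put
\[
\Sigma=\Delta\cup x_1^{-1}\Delta x_1\cup\dots\cup x_\ell^{-1}\Delta x_\ell .
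\]

\begin{proposition}\label{P-main}
For every $\eta\in(0,1/2)$ there is a $C$ such that the following holds for all large $n$ and all $\ell\geq1$. Let $D\subseteq V$ have $\lfloor(1-\eta)n\rfloor$ points. Then every nonempty family $\cX\subseteq\Alt(D)^\ell$ has a subfamily $\cW$ with
\[
|\cW|\geq(5n)^{-\eta\ell n}|\cX|
\]
such that $\Sigma$ controls $K^\cW$ with constant $C$.
\end{proposition}

\begin{proof}
Again ``bounded'' means bounded in terms of $\eta$. We begin by choosing $\cW$.

Let $j=\lceil\log_5n\rceil$, fix an injection $\sigma:D\to\F^j$, and put $I=\{1,\dots,\ell\}\times D$. To a tuple $w\in\cX$ we associate the vector
\[
\bar w=\big(\sigma(w_i(u))\big)_{(i,u)\in I}\in(\F^j)^I,
\]
which determines $w$. By the Gilbert--Varshamov bound there are a $\delta>0$, depending only on $\eta$, and a subspace $\cC_0\subseteq\F^I$ of codimension at most $\eta|I|$ whose nonzero vectors have at least $\delta|I|$ nonzero entries. The subspace $\cC=\cC_0\otimes\F^j$ of $(\F^j)^I$ has index at most $(5n)^{\eta\ell n}$, and each of its nonzero vectors is nonzero at $\delta|I|$ or more positions of $I$. Choose the coset of $\cC$ which contains $\bar w$ for the largest number of $w\in\cX$, and let $\cW$ be the set of those $w$. It has the required size.

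Next we fix some points outside $D$. Let $L=\lfloor\eta n/200\rfloor$. In $V\setminus D$ choose disjoint copies $\Omega_1,\dots,\Omega_L$ of $\F^3$, a set $Z$ of $L$ further points, and two more points. Let $\tau$ be the transposition of the last two. The perfect group $\SL_3(\F)$ acts on each $\Omega_a$ by even permutations. If $A$ is the algebra of functions $\cW\times\{1,\dots,L\}\to\F$, we thus have
\[
\EL_3(A)=\big(\SL_3(\F)^L\big)^\cW\subseteq K^\cW .
\]
The rest of the proof consists of three claims. The first says that short words can test many values of $w_i$ in parallel.

\begin{claim}
Let $1\leq i\leq\ell$, let $B\subseteq D$, let $u_1,\dots,u_L\in D$ be distinct, and let $\gamma_a\in\Alt(\Omega_a)$ for $1\leq a\leq L$. Then the element $y\in K^\cW$ defined by
\[
y(w)=\prod_{a\,:\,w_i(u_a)\in B}\gamma_a
\]
is a word of bounded length in $\Sigma$.
\end{claim}

\begin{proof}[Proof of Claim 1]
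The set $B$ is a disjoint union of boundedly many sets of at most $L$ points, and each $\gamma_a$ is a product of at most $125$ cycles of length $3$. We may therefore assume that $|B|\leq L$, and that $\gamma_a$ is a $3$-cycle for $a$ in some set $J$ and is trivial otherwise. Choose an injection $v\mapsto v^*$ from $B$ to $Z$, and distinct points $p_a,q_a\in\Omega_a$. Consider the constant functions
\[
z=\prod_{v\in B}(v\ v^*),\qquad h=\prod_{a\in J}(u_a\ p_a),\qquad h'=\prod_{a\in J}(u_a\ q_a),
\]
and put
\[
c=x_i^{-1}zx_i,\qquad y'=(chc^{-1}h')^2 .
\]
If any of $z,h,h'$ is odd, we multiply it by $\tau$. This does not change $y'$, because $\tau$ commutes with all the permutations involved and each of $z,h,h'$ occurs an even number of times. So $y'$ is a word of length eight in $\Sigma$, and we may ignore $\tau$ in computing it.

Since $w_i$ is supported on $D$, the permutation $c(w)$ exchanges $w_i^{-1}(v)$ with $v^*$ for each $v\in B$ and fixes all other points. Let $u_a'$ be the image of $u_a$ under $c(w)$. Then $u_a'\in Z$ if $w_i(u_a)\in B$, and $u_a'=u_a$ otherwise. The sets $\{u_a,u_a',p_a,q_a\}$ are pairwise disjoint, so
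\[
y'(w)=\prod_{a\in J}\big((u_a'\ p_a)(u_a\ q_a)\big)^2 .
\]
The factor indexed by $a$ is trivial if $w_i(u_a)\in B$. Otherwise it is the $3$-cycle $\beta_a=((u_a\ p_a)(u_a\ q_a))^2$, which does not depend on $w$. Consequently $(\prod_{a\in J}\beta_a)y'^{-1}$ has at $w$ the value $\prod\beta_a$, taken over those $a\in J$ with $w_i(u_a)\in B$. Some element of $\Delta$ conjugates $\beta_a$ to $\gamma_a$ for all $a\in J$, and it conjugates this function to $y$.
\end{proof}

\begin{claim}
The set $\Sigma$ controls $\EL_3(A)$ with a bounded constant.
\end{claim}

\begin{proof}[Proof of Claim 2]
Let $U_0$ be the space of functions on $\cW$ of the form $w\mapsto\varphi(\bar w)+c$, where $\varphi$ is a linear form on $(\F^j)^I$ and $c\in\F$. Let $U=U_0^L\subseteq A$. This subspace contains $1$ and separates the points of $\cW\times\{1,\dots,L\}$, so it generates $A$. By Lemmas \ref{L-EL} and \ref{L-control}(1), it suffices to control $e_{12}(U)$, $e_{23}(U)$ and $e_{31}(U)$. The three cases are alike, and we treat the first.

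Choose uniformly and independently an index $i$, an injection $a\mapsto u_a$ from $\{1,\dots,L\}$ to $D$, a linear form $f$ on $\F^j$, and scalars $t_a,c_a\in\F$. Define a random element $\lambda=(\lambda_a)_a$ of $U$ by
\[
\lambda_a(w)=t_af\big(\sigma(w_i(u_a))\big)+c_a .
\]
Every possible value of $e_{12}(\lambda)$ is a word of bounded length in $\Sigma$. Indeed, it is the product of an element of $\Delta$ and five elements of the form treated in Claim 1, one for each $s\in\F$, with $B=(f\circ\sigma)^{-1}(s)$ and $\gamma_a=e_{12}(t_as)$.

Let $\psi=(\psi_a)_a$ be a nonzero linear form on $U$. If some $\psi_a$ is nonzero on the constants, then $\psi(\lambda)$ is uniformly distributed, owing to $c_a$.

Otherwise, fix $a$ with $\psi_a\neq0$. There is a vector $v\in(\F^j)^I$ such that $\psi_a$ takes the value $\varphi(v)$ on the function $w\mapsto\varphi(\bar w)$, for every $\varphi$. This vector is nonzero. It lies in $\cC$, since a form which vanishes on $\cC$ gives a constant function on $\cW$. The pair $(i,u_a)$ is uniformly distributed in $I$, so $f(v_{(i,u_a)})\neq0$ with probability at least $4\delta/5$. Conditionally on this event $\psi(\lambda)$ is uniformly distributed, owing to $t_a$.

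In both cases
\[
\E\,\big|e^{2\pi\sqrt{-1}\,\psi(\lambda)/5}-1\big|^2\geq2\cdot\frac{4\delta}5\geq\delta .
\]
By Lemma \ref{L-control}, the possible values of $e_{12}(\lambda)$ control the abelian group $e_{12}(U)$ with constant $2/\sqrt\delta$.
\end{proof}

For $g\in K$ and $\cU\subseteq\cW$, let $g^\cU\in K^\cW$ be equal to $g$ on $\cU$ and to $1$ elsewhere.

\begin{claim}
Every $g^\cU$ is a word of bounded length in $\EL_3(A)\cup\Delta$.
\end{claim}

\begin{proof}[Proof of Claim 3]
By Lemma \ref{L-factor} we may assume that $g$ consists of at most $L$ disjoint $3$-cycles. After conjugating by an element of $\Delta$, we may assume that they lie in distinct sets $\Omega_a$. Since $\Alt(125)$ is simple, each of its elements is a product of boundedly many conjugates of a fixed nontrivial element of $\SL_3(\F)$. Working in all the $\Omega_a$ at once, we write $g$ as a product of boundedly many elements $k\alpha k^{-1}$ with $k\in K$ and $\alpha\in\SL_3(\F)^L$. Then $g^\cU$ is the product of the corresponding elements $k\alpha^\cU k^{-1}$, and $\alpha^\cU\in\EL_3(A)$.
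\end{proof}

By Claims 2 and 3, the set $\Sigma$ controls all the elements $g^\cU$ with a bounded constant. It remains to show that these control $K^\cW$.

Choose $g$ and $\cU$ uniformly and independently. Let $\xi$ be a vector in a nontrivial irreducible representation of $K^\cW$. For some $w$, the factor of $K^\cW$ indexed by $w$ has no nonzero invariant vector. Since $g^{\cU\cup\{w\}}=g^{\cU\setminus\{w\}}g^{\{w\}}$, we get
\begin{align*}
2\|\xi\|^2=\E\|g^{\{w\}}\xi-\xi\|^2
&\leq2\,\E\|g^{\cU\cup\{w\}}\xi-\xi\|^2+2\,\E\|g^{\cU\setminus\{w\}}\xi-\xi\|^2\\
&=4\,\E\|g^\cU\xi-\xi\|^2 .
\end{align*}
Lemma \ref{L-control} completes the proof.
\end{proof}

\section{Linear characters and primitive groups}

This section prepares the upper bound. The first lemma is known (compare \cite{LW,MW}), and we include its short proof.

\begin{lemma}\label{L-ab}
Let $G$ be a finite group generated by a set $S$ with $|S|\leq r$ and $\kappa(G,S)\geq\e$. A subgroup $H$ of index $m$ is generated by $k=(r-1)m+1$ elements and has at most $(1+2\pi/\e)^k$ linear characters.
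\end{lemma}

\begin{proof}
A Schreier transversal gives generators $h_1,\dots,h_k$ of $H$. Let $\chi$ be a nontrivial linear character of $H$, so that the induced representation has no nonzero invariant vector. The unit vector which is constant on the transversal is moved by each $s\in S$ by at most $\max_i|\chi(h_i)-1|$. This maximum is therefore at least $\e$. Applying this to quotients of characters, we see that any two distinct characters differ by at least $\e$ on some $h_i$. Now divide the circle into $\lfloor2\pi/\e\rfloor+1$ arcs of length less than $\e$.
\end{proof}

A linear group is \emph{primitive} if it is irreducible and preserves no decomposition of the space as a direct sum of proper subspaces.

\begin{lemma}\label{L-prim}
There is an absolute constant $C$ with the following property. The images in $\PGL_d(\mathbb C)$ of the finite primitive subgroups of $\GL_d(\mathbb C)$ lie in at most $C^d$ conjugacy classes, and each image $Q$ satisfies $|Q|\leq C^dd!$ and $|Z(Q)|\leq C^d$.
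\end{lemma}

\begin{proof}
We may assume $d\geq2$. Collins \cite{Col} proved that $|Q|\leq(d+1)!$ for $d>12$, and Jordan's theorem bounds $|Q|$ for the remaining $d$. This gives the bound on $|Q|$.

Let $P$ be primitive, with centre $Z$, and put $Q=P/Z$. Write $F$ and $F^*$ for the Fitting and generalized Fitting subgroups of $P$. We recall their standard structure (see \cite{Col}). The centralizer of $F^*$ is $Z$, and
\[
F^*/Z=F/Z\times S_1\times\dots\times S_t,
\]
where $F/Z$ is abelian of order $e^2$ and the $S_j$ are nonabelian simple groups. Each $S_j$ has a nontrivial projective representation of some degree $d_j\geq2$, and $ed_1\cdots d_t\leq d$. In particular $t\leq\log_2d$.

Let $T$ be the product of those $S_j$ which are alternating. It is normal in $Q$, and we put $B=Q/T$. We claim that
\begin{equation}\label{E-B}
\log|B|=O(\log^2d).
\end{equation}
The kernel of the action of $Q$ on $F^*/Z$ acts trivially on the quasisimple components. It therefore embeds in $\operatorname{Hom}(F/Z,Z)$ and has order at most $e^2$. The image of this action lies in $\Aut(F/Z)\times\Aut(\prod_jS_j)$, and $\log|\Aut(F/Z)|=O(\log^2d)$.

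If $S_j$ is alternating, then $|\Out(S_j)|\leq4$. If it is not, then $\log|S_j|=O(\log^2d_j)$, by the classification and the bounds of Landazuri and Seitz \cite{LaS} on minimal projective degrees. Moreover $|\Aut(S_j)|\leq|S_j|^2$, as $S_j$ has two generators. The permutations of the factors contribute at most $t!$. Since $\sum_j\log^2d_j\leq\log^2d$, this proves \eqref{E-B}. As $T$ has trivial centre, we also get $|Z(Q)|\leq|B|\leq C^d$.

We now count the groups $Q$ up to isomorphism. The bound on $|Q|$ shows that the alternating factors have degree $O(d)$, so there are $\exp O(\log^2d)$ choices for $T$. By Pyber's theorem \cite{Pyb}, there are $\exp O(\log^3b)$ groups of order at most $b$, which leaves $\exp O(\log^6d)$ choices for $B$. Since $T$ has trivial centre, $Q$ is determined by a homomorphism $B\to\Out(T)$. There are at most $(4^tt!)^{\log_2|B|}$ of these. Altogether there are $\exp O(\log^6d)$ groups $Q$.

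It remains to count the irreducible projective representations of a given $Q$. Their number is at most $|H_2(Q)|\,k(Q)$, where $k(Q)$ is the number of conjugacy classes. As $T$ is perfect, the Hochschild--Serre spectral sequence and the standard bounds on Schur multipliers \cite{Kar} give
\[
|H_2(Q)|\leq|H_2(T)|\,|H_2(B)|\leq6^t\,|B|^{\log_2|B|}.
\]
An alternating group of degree $O(d)$ has $\exp O(\sqrt d)$ conjugacy classes, so $k(Q)\leq|B|\,k(T)\leq\exp O(\sqrt d\log d)$. The number of conjugacy classes of images is thus $\exp O(\sqrt d\log d)$, which is at most $C^d$.
\end{proof}

\section{The growth formula}

\begin{theorem}\label{T-formula}
For every $r\geq2$ we have $\rho(r,\e)\leq r-1$ for all $\e>0$, and
\[
\lim_{\e\to0}\underline\rho(r,\e)=\lim_{\e\to0}\rho(r,\e)=r-1 .
\]
\end{theorem}

This theorem and Theorem \ref{th1} are consequences of Lemmas \ref{L-lower} and \ref{L-upper} below. The proof of the first also establishes Theorem \ref{th2}.

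\begin{lemma}\label{L-lower}
For all $r\geq2$ and $\eta>0$ there is an $\e>0$ such that $R_{r,\e}(N)\geq(N!)^{r-1-\eta}$ for all large $N$.
\end{lemma}

\begin{proof}
Put $\ell=r-1$, fix $\theta\in(0,1/2)$ with $(2\ell+1)\theta<\eta$, and fix an integer $m\geq1/\theta$ with $m\equiv1\pmod6$. For large $n$, take $a,b\in K=\Alt(n)$ from Lemma \ref{L-two}, applied with $\theta$. Let $D$ be a set of $d=\lfloor(1-\theta)n\rfloor$ points fixed by $b$, and let
\[
\cX=\{w\in\Alt(D)^\ell\mid w_1^m=1\}.
\]
These are permutation models for the free product of $\mathbb Z/m$ with a free group of rank $\ell-1$. We count them by letting $w_1$ run over the conjugates of a product of $\lfloor d/m\rfloor$ disjoint $m$-cycles, which are even permutations. Stirling's formula gives
\[
\log|\cX|\geq(\ell-1/m)(1-\theta)\,n\log n-O(n).
\]
Proposition \ref{P-main}, applied with $\theta$, yields a subfamily $\cW$ with
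\[
\log|\cW|\geq\big(\ell-(2\ell+1)\theta\big)\,n\log n-O(n).
\]
Thus $M=|\cW|$ is at least $(n!)^{r-1-\eta}$ for large $n$.

In $G=K^\cW$ consider the set
\[
S=\{a,\ bx_1,\ x_2,\dots,x_\ell\},
\]
where $a$ and $b$ are viewed as constant functions. It has at most $r$ elements. The elements $b$ and $x_1$ commute, and $b^3=x_1^m=1$, so $(bx_1)^m=b$. Hence $S$ controls $\{a,b,x_1,\dots,x_\ell\}$ with constant $m+1$. It then controls $\Delta$ by Lemma \ref{L-two}, therefore $\Sigma$, and therefore $G$ by Proposition \ref{P-main}. All the constants are independent of $n$. By Lemma \ref{L-control}(2), the set $S$ generates $G$ and $\kappa(G,S)\geq\e$ for some $\e=\e(r,\eta)>0$. This proves Theorem \ref{th2}.

Composing the $M$ coordinate projections of $G$ with the standard representation of $K$ gives $M$ inequivalent irreducible representations of dimension $n-1$. Take $n=N+1$.
\end{proof}

\begin{lemma}\label{L-upper}
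For all $r\geq2$ and $\e>0$ there is a $C$ such that $R_{r,\e}(N)\leq C^N(N!)^{r-1}$ for all $N$.
\end{lemma}

\begin{proof}
Constants below depend only on $r$ and $\e$. Let $G$ be one of the groups in the definition of $R_{r,\e}$. An irreducible representation of $G$ of dimension $n$ is induced from a representation $\pi$ of a subgroup $H$ such that $\pi(H)$ is primitive. Write $m=[G:H]$ and $d=\dim\pi$, so that $n=md$. For given $m$ there are at most $m(m!)^{r-1}$ choices for $H$, as one sees by counting transitive actions. By Lemma \ref{L-ab}, the group $H$ has $k=(r-1)m+1$ generators.

By Lemma \ref{L-prim}, there are at most $C^d$ choices, up to conjugacy, for the image $Q$ of $H$ in $\PGL_d(\mathbb C)$. The group $Q/Z(Q)$ acts freely by conjugation on the surjections $H\to Q$. Their number up to conjugacy is therefore at most
\[
|Z(Q)|\,|Q|^{k-1}\leq C^d(C^dd!)^{(r-1)m}.
\]
Two representations which define the same homomorphism to $\PGL_d(\mathbb C)$ differ by a linear character of $H$, and Lemma \ref{L-ab} leaves at most $C^m$ choices for this character. The number of irreducible representations of dimension $n$ is thus at most
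\[
\sum_{md=n}C_1^n\big(m!\,(d!)^m\big)^{r-1}\leq nC_1^n(n!)^{r-1},
\]
since $m!\,(d!)^m$ is the order of a subgroup of the symmetric group of degree $n$. Summing over $n\leq N$ proves the lemma.
\end{proof}

\begin{remark}
We do not determine $\rho(r,\e)$ for a fixed $\e$. Nor do we decide whether the group in the next corollary can be chosen to have property (T).
\end{remark}

Recall that a finitely generated group has \emph{property $(\tau)$} if the Kazhdan constants of its finite quotients, with respect to a fixed finite generating set, are bounded away from zero. The corollary uses three further published results.

\begin{enumerate}
\item[(a)] Some group with property (T) maps onto infinitely many alternating groups \cite{CK}.
\item[(b)] The product $\prod_{n\geq5}\Alt(n)$ has a finitely generated subgroup which contains the direct sum and whose quotient by the direct sum has no nontrivial finite quotient. These are the frame subgroups of \cite{KN}.
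\item[(c)] There is a $c$ such that if $X$ is a normal subset of a nonabelian finite simple group $K$ with $|X|>1$, then $X^m=K$ for all $m\geq c\log|K|/\log|X|$ \cite{LiS}.
\end{enumerate}

\begin{corollary}\label{C-tau}
There is a finitely generated residually finite group with property $(\tau)$ which, for infinitely many $n$, has at least $(n!)^{1/2}$ subgroups of index $n$ and at least $(n!)^{1/2}$ irreducible representations of dimension $n-1$.
\end{corollary}

\begin{proof}
By (a), let $\Lambda$ have property (T) and map onto $K_k=\Alt(n_k)$, where $n_1<n_2<\cdots$ and $n_1$ is large. Apply Proposition \ref{P-main} with $\ell=1$, $\eta=1/10$ and $\cX=\Alt(D)$. We obtain groups $G_k=K_k^{\cW_k}$ with $|\cW_k|\geq(n_k!)^{1/2}$, diagonal subgroups $\Delta_k$, and tautological elements $y_k\in G_k$. Put
\[
P=\prod_kG_k,\qquad P_m=\prod_{k\leq m}G_k,\qquad y=(y_k)_k\in P.
\]
Let $S\subseteq P$ consist of $y$ and the images in $\prod_k\Delta_k$ of a finite generating set of $\Lambda$.

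The $K_k$ are pairwise nonisomorphic simple groups, so $\Lambda$ maps onto $\prod_{k\leq m}\Delta_k$. Hence, in $P_m$, the set $S$ controls $\Delta_k$ and $y^{-1}\Delta_ky=y_k^{-1}\Delta_ky_k$ for each $k\leq m$. It therefore controls $G_k$. The constants are independent of $k$ and $m$. In a nontrivial irreducible representation of $P_m$, some $G_k$ has no nonzero invariant vector. Applying Lemma \ref{L-control}(3) to a uniform element of $S$, we conclude that $\inf_m\kappa(P_m,S)>0$.

We now enlarge $\langle S\rangle$ so that it has no other finite quotients. Let $E\subseteq\prod_k\Delta_k$ be the projection of the group in (b), with generators $e_1,\dots,e_t$. For each $k$, some $e_j$ moves at least $n_k/t$ points in $K_k$. Its conjugacy class $X$ then satisfies $\log|X|\geq c'\log|K_k|$, with $c'>0$ independent of $k$. Apply (c) to $XX^{-1}$ in each coordinate of $P$, taking equal conjugators for the other generators so that they cancel. This shows that every element of $P$ is a finite product of $P$-conjugates of the $e_j^{\pm1}$. Thus $S$ lies in a group $\Gamma\subseteq P$ which is generated by $E$ and finitely many of its conjugates.

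The group $\Gamma$ is finitely generated and residually finite. It contains $\Delta_k$ and $y^{-1}\Delta_ky$, and hence $G_k$, for every $k$. By (b), the quotient $\Gamma/\bigoplus_kG_k$ is generated by subgroups with no nontrivial finite quotient, so it has none itself. A homomorphism from $\Gamma$ to a finite group kills $G_k$ for all $k$ larger than some $m$. Since $\Gamma$ is the direct product of $P_m$ and $\Gamma\cap\prod_{k>m}G_k$, the homomorphism factors through $P_m$. Therefore $\Gamma$ has property $(\tau)$. The $|\cW_k|$ coordinate projections of $\Gamma$ onto $\Alt(n_k)$ have distinct kernels, and they provide the required subgroups and representations.
\end{proof}

\end{document}
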